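\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\BP}{\mathbb P}
\newcommand{\BL}{\mathbb L}
\newcommand{\BF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ot}{\otimes}
\newcommand{\La}[1]{\Lambda^{#1}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{On secant varieties of rational homogeneous varieties}
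\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cone over the secant variety of any rational homogeneous variety, in any homogeneous embedding, is normal and has rational singularities. We describe the minimal generators of its ideal in terms of the conormal bundle and find that they have degree at most five. This bound is optimal: the secant variety of $E_8/P_1\subset\BP^{3874}$ needs quintic generators.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $K$ of characteristic zero. Let $V=V_\lambda$ be a nontrivial irreducible module for a semisimple group $G$, and let $X=G/P\subset \BP V^*$ be the closed orbit. Write $\sigma(X)$ for its variety of secant lines and $\hat\sigma(X)\subset V^*$ for the affine cone over $\sigma(X)$.

Landsberg and Weyman \cite{LW} proved that $\hat\sigma(X)$ is normal with rational singularities when $X$ is a minimally embedded compact Hermitian symmetric space (CHSS) of rank three. In these cases they showed that cubics generate the ideal, except for the spinor variety of $D_7$, which needs quartics. Raicu \cite{Ra} later proved generation by cubics for Segre--Veronese varieties, and Manivel \cite{Ma} studied the cubic and quartic equations for spinor varieties. The local structure of $\sigma(X)$ for Hermitian symmetric $X$ is examined in \cite{MOZ,MM,Ga}. For arbitrary smooth varieties there are results on singularities and equations \cite{Ul,CS,CLPS,ChP}, but they require a sufficiently positive embedding.

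Here we make no assumption on $G$, $P$ or $\lambda$.

\begin{theorem}\label{singthm}
Let $X\subset\BP V^*$ be any homogeneously embedded rational homogeneous variety. Then $\hat\sigma(X)$ is normal and has rational singularities. In particular $\sigma(X)$ is arithmetically Cohen--Macaulay.
\end{theorem}

Let $I$ be the ideal of $X$ and let $\cN=N^*_{X/\BP V^*}(1)$. Differentiation gives a map $I_2\to H^0(X,\cN(1))$.

\begin{theorem}\label{genthm}
For every such $X$, the minimal generators of the ideal of $\sigma(X)$ form the following $G$-modules:
$$\begin{array}{c|c}
\text{degree}&\text{generators}\\ \hline
3& S^3V\cap (I_2\ot V)\\
4& \coker\big(\La2 I_2\to H^0(X,\La2\cN(2))\big)\\
5& H^1(X,\La3\cN(2))
\end{array}$$
There are no generators in any other degree.
\end{theorem}

Here and below $\La i\cN(k)$ means $(\La i\cN)\ot\cO_X(k)$. The first row is known \cite{LM}. Theorems \ref{singthm} and \ref{genthm} are proved in \S\ref{method}, using propositions established in \S\S\ref{casimir}--\ref{short}.

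The examples cited above suggest that degree four might always be enough. This is false.

\begin{theorem}\label{e8thm}
Let $X=E_8/P_1\subset\BP^{3874}$. The minimal generators of the ideal of $\sigma(X)$ include the module $V_{2\omega_3}$ in degree five.
\end{theorem}

\begin{corollary}\label{chss}
If $X$ is a minimally embedded CHSS of any rank, possibly reducible, then cubics and quartics generate the ideal of $\sigma(X)$.
\end{corollary}

Both statements are deduced from Theorem \ref{genthm} in \S\ref{examples}. We do not classify the $X$ for which quintics are needed.

Theorems \ref{singthm} and \ref{genthm} rest on the following vanishing result, proved in \S\ref{casimir}.

\begin{proposition}\label{vanish}
Let $k\ge0$. Then $H^j(X,\La i\cN(k))=0$ if $j\geq 1$ and $j+k>i$, and also if $j\ge2$ and $j+k=i$.
\end{proposition}

Like \cite{LW}, we use the geometric technique of \cite{We}. We apply it to the Hilbert scheme of two points on $X$ and move the computation to the diagonal of $X\times X$. There the Casimir operator reduces the problem to the symmetric powers of the jet bundle, which we study by filtering them with Schubert modules. For CHSS the cohomology of these symmetric powers was computed in \cite{LWtan}.

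\subsection*{Notation}
The group $G$ is simply connected, and simple roots $\alpha_j$ and fundamental weights $\omega_j$ are numbered as in Bourbaki. Put $\mu_j=\langle\mu,\alpha_j^\vee\rangle$. A node $j$ is \emph{marked} if $\lambda_j>0$. In a simply laced factor all roots are long.

The Borel subgroup $B\subset P$ has the negative roots. Its character $K_\mu$ gives a line bundle $L_\mu$, with $H^0(G/B,L_\mu)=V_\mu$ for dominant $\mu$. We put $L=L_\lambda=\cO_X(1)$. The maximal and minimal parabolics attached to $j$ are $P_j$ and $B_j$, and $\pi_j:G/B\to G/B_j$ is the projection.

We identify $B$-modules and $P$-modules with homogeneous bundles. A $P$-module has the same cohomology on $G/B$ as on $X$. The irreducible $P$-module with highest weight $\mu$ is $E_\mu$. A sheaf is \emph{acyclic} if its higher cohomology vanishes.

We write $S=\operatorname{Sym}V$, $R=S/I$ and $\Gamma F=\bigoplus_{k\ge0}H^0(F(k))$. The bundle $\cJ$ of $1$-jets of $L$ fits in the exact sequence $0\to\cN\to V\ot\cO_X\to\cJ\to0$.

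\section{Method of proof}\label{method}

\subsection{The geometric technique}

\begin{theorem}[{\cite[Theorem 5.1.2]{We}}]\label{weyman}
Let $0\to\xi\to V\ot\cO\to\eta\to0$ be an exact sequence of vector bundles on a smooth projective variety. Let $q$ be the natural map from the total space of $\eta^*$ to $V^*$. Then $Rq_*\cO$ is represented by a minimal complex of graded free $S$-modules whose $p$-th term is $\bigoplus_d H^{d-p}(\La d\xi)\ot S(-d)$.
\end{theorem}

Take $\eta$ to be the tautological rank two bundle of $L$ on the Hilbert scheme $X^{[2]}$. The image of $q$ is $\hat\sigma(X)$, and $\cO_{X^{[2]}}$ is acyclic. We shall prove that
\begin{equation}\label{goal}
H^j(X^{[2]},\La d\xi)=0\qquad\text{for } j\ge d>0 .
\end{equation}
The complex then has no negative terms and its zeroth term is $S$, so $Rq_*\cO=\cO_{\hat\sigma(X)}$. As the source of $q$ is smooth, $\hat\sigma(X)$ is normal with rational singularities. By \cite[Theorem 1]{Ko}, this conclusion holds even if $q$ is not birational. Moreover $H^{d-1}(\La d\xi)$ is the space of minimal generators of the ideal in degree $d$.

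\subsection{Reduction to the conormal bundle}
The algebra $R$ is Koszul \cite{IM,Be}. Let $\cA=S[Y_1,Y_2,\dots]\to R$ be its $G$-equivariant minimal model \cite[\S7.2]{Av}. The space of variables $Y_p$ has homological degree $p$ and internal degree $p+1$, and $Y_1=I_2$. Set $Y_0=V$. The cotangent complex $\BL=\Omega_{\cA}\ot_{\cA}R$ has terms $\BL_p=Y_p\ot R(-p-1)$. We need the following auxiliary statements; for Grassmannians, compare \cite{Wa,CI}.

\begin{proposition}\label{cotangent}
\begin{enumerate}
\item $H_p(\BL)_d=0$ for $p\ge1$ and $d\ge p+3$.
\item $I_d\to H^0(\cN(d-1))$ is surjective for $d\ge3$.
\item $\La2I_2\ot R_{k-2}\to H^0(\La2\cN(k))$ is surjective for $k\ge3$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{singthm} and \ref{genthm}, assuming Propositions \ref{vanish} and \ref{cotangent}]
Let $\mathcal X$ be the blowup of the diagonal in $X\times X$, with exceptional divisor $\Delta$. It is a double cover of $X^{[2]}$. A superscript $+$ denotes invariants under the covering involution. Let $L',L''$ be the two pullbacks of $L$. On $\mathcal X$ we have the exact sequence
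$$0\to\xi\to V\ot\cO\to L'\oplus L''\to L|_\Delta\to0,$$
whose last map is the difference. The involution acts by $+1$ on $\xi|_\Delta$ and by $-1$ on $L|_\Delta$.

Consider the Koszul complex $\mathcal K_d$ with $\La iV\ot S^{d-i}(L'\oplus L'')$ in homological degree $i$. Locally, the map $V\ot\cO\to L'\oplus L''$ is the direct sum of $\xi\to0$, the identity of $\cO$, and multiplication by an equation of $\Delta$. Hence
$$\mathcal H_d(\mathcal K_d)=\La d\xi,\qquad \mathcal H_i(\mathcal K_d)=\La i\xi|_\Delta\ot L^{d-i}\quad(0\le i<d).$$
On the projective bundle $\Delta\to X$, the bundle $\xi|_\Delta/\cN$ restricts to $\Omega^1(1)$ on each fibre. Its positive exterior powers therefore have zero derived direct image. So for $i<d$,
$$H^j(\mathcal H_i(\mathcal K_d))=H^j(X,\La i\cN(d-i)),$$
and the involution acts on this group by $(-1)^{d-i}$.

Let $C_{p,d}=\mathbb H^{-p}(\mathcal K_d/\La d\xi[d])^+$. In the hypercohomology spectral sequence, the terms contributing to $C_{p,d}$ are the $H^j(\La i\cN(k))$ with $i-j=p$ and with $k=d-i\geq2$ even. By Proposition \ref{vanish}, the only such term with $j>0$ and $p\le2$ that can be nonzero is $H^1(\La3\cN(2))$. Differentials raise $j$ by at least two, so none of them affects the terms with $p\le2$. Thus $C_{p,d}=0$ for $p<0$, and for $0\le p\le2$,
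$$C_{p,d}=\begin{cases}H^0(\La p\cN(d-p))&\text{if $d-p$ is positive and even},\\
H^1(\La3\cN(2))&\text{if }(p,d)=(2,5),\\ 0&\text{otherwise.}\end{cases}$$

The terms of $\mathcal K_d$ are acyclic. Their sections form the degree $d$ part of the Koszul complex of $R\ot R$ on the elements $u\ot1+1\ot u$, $u\in V$. Changing the sign of $V$ in the second factor identifies its homology with $T_{p,d}$, where $T_p=\Tor_p^S(R,R)$. For $d>0$ we obtain the exact sequence
\begin{equation}\label{les}
T^+_{p+1,d}\to C_{p+1,d}\to H^{d-p}(X^{[2]},\La d\xi)\to T^+_{p,d}\to C_{p,d}.
\end{equation}

The involution acts on $T_{p,d}$ as $(-1)^d$ times the exchange of the two copies of $R$. Computing with $\cA\ot_S\cA$ gives
$$T_0=R,\qquad T_1=I/I^2,\qquad T_2/(T_1\cdot T_1)=H_2(\BL).$$
The exchange acts on these by $+1,-1,-1$ respectively, since it negates the generators $y\ot1-1\ot y$ of the ideal of the diagonal. Up to nonzero scalars, the maps $T_{p,d}\to H^0(\La p\cN(d-p))$ are the identity for $p=0$ and differentiation for $p=1$. They take products to wedge products.

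It follows that $T^+_{0,d}\to C_{0,d}$ is bijective. The map $T^+_{1,d}\to C_{1,d}$ is a map between zero spaces unless $d\ge3$ is odd, and then its kernel is $H_1(\BL)_d$. By Proposition \ref{cotangent} it is always surjective, and it is injective for $d\ne3$. Now \eqref{les} gives \eqref{goal}, and hence Theorem \ref{singthm}.

Next take $p=1$ in \eqref{les}. For $d=3$ we get the cubics singular along $X$, which is the first row of the table. For $d\neq3$ we get the cokernel of $T^+_{2,d}\to C_{2,d}$. If $d$ is even, $T^+_{2,d}$ is the image of $\La2I_2\ot R_{d-4}$. This gives the second row and, by Proposition \ref{cotangent}(3), no generators in even degree $d\ge6$. Finally $T_{2,5}^+=H_2(\BL)_5=0$, and $C_{2,d}=0$ for all other odd $d$.
\end{proof}

\subsection{Linear bundles}
Let $U$ be the Koszul dual of $R$, that is, the tensor algebra of $V^*$ modulo $V_{2\lambda}^*$. Then $U_m^*\subset V^{\ot m}$ consists of the tensors killed by multiplying any two adjacent factors into $R_2$. Evaluating the last factor gives a map $\partial:U_m^*\ot\cO\to U_{m-1}^*\ot L$. Call its kernel $\Psi_m$, with $\Psi_0=\cO$. Since $R$ is Koszul, each $\Psi_m$ is acyclic and there are exact sequences
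\begin{equation}\label{psi}
0\to\Psi_{m+1}\to U_{m+1}^*\ot\cO\to\Psi_m(1)\to0 .
\end{equation}

Call a bundle $F$ \emph{linear} if $F\ot\Psi_m$ is acyclic for every $m\ge0$. In that case \eqref{psi} shows that $F(1)$ is linear and that $\Gamma F$ has a linear $R$-free resolution, with
$$\Tor^R_m(\Gamma F,K)=H^0(F\ot\Psi_m)\quad\text{in degree } m.$$

\begin{proposition}\label{jets}
\begin{enumerate}
\item $S^i\cJ$ is linear for all $i\ge0$.
\item The map $V\ot H^0(S^{i-1}\cJ\ot\Psi_m)\to H^0(S^i\cJ\ot\Psi_m)$ is surjective for $i\ge m+2$.
\end{enumerate}
\end{proposition}

We prove this in \S\S\ref{schubert}--\ref{short}. First we show that it implies the two propositions used above.

\section{Proof of Propositions \ref{vanish} and \ref{cotangent}}\label{casimir}

Let $\hat\fg=\fg\oplus KD$, where $D$ is central and acts by $1$ on $V$. Let $\Omega\in\fg\ot\fg$ be the Casimir tensor, and put $c(\mu)=(\mu,\mu+2\rho)$. Write
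$$\textstyle\sum_a z_a\ot z^a=(\lambda,\lambda)\,D\ot D-\Omega .$$
This tensor kills $V_{2\lambda}\subset V\ot V$, which gives Kostant's equations
\begin{equation}\label{kostant}
\textstyle\sum_a (z_au)(z^av)=0\ \text{ in }R_2\qquad(u,v\in V).
\end{equation}
For $u\in V$ and a $\hat\fg$-module $W$, define $\varepsilon_u:U_m^*\ot W\to U_{m+1}^*\ot W$ by restricting the map
$$v_1\ot\cdots\ot v_m\ot w\mapsto\sum_{p=0}^m(-1)^p\sum_a v_1\ot\cdots\ot v_p\ot z_au\ot z^a(v_{p+1}\ot\cdots\ot v_m\ot w).$$
The image lies in $U^*_{m+1}\ot W$. Indeed, when two adjacent factors are multiplied, the two terms having $u$ in those factors cancel by \eqref{kostant}, and the other terms vanish.

The superalgebra in the next proof, and its relation to $U$, appear in \cite{CP}. The argument identifying its relations is that of Gabber and Kac \cite[\S9.11]{Kac}.

\begin{lemma}\label{verma}
Let $W$ be finite dimensional, with $D$ acting by $d$ and with all highest weights strictly less than $d\lambda$. Then the images of the $\varepsilon_u$, $u\in V$, span $U_{m+1}^*\ot W$.
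\end{lemma}

\begin{proof}
Give $\hat\fg$ the invariant form for which $(z_a)$ and $(z^a)$ are dual bases. The lowest weight $\alpha_0$ of the $\hat\fg$-module $V^*$ is then isotropic. Let $\fB=\bigoplus_n\fB_n$ be the contragredient Lie superalgebra obtained by adjoining $\alpha_0$ as an odd simple root, graded by the coefficient of $\alpha_0$. We have
$$\fB_{-1}=V,\quad \fB_0=\hat\fg,\quad\fB_1=V^*,\qquad [u,e]=\textstyle\sum_a\langle z_au,e\rangle z^a .$$

Let $M$ be a graded $\fB$-module that is bounded below and has finite dimensional pieces. The generalized Casimir operator acts on $M$ and commutes with $\fB$ (\cite{Kac78}; cf.\ \cite[Theorem 2.6]{Kac}). Suppose a copy of $V_\nu^*$ with $D=-e$ is killed by $\fB_{-1}$, or occurs in $M/\fB_1M$. By the formula for lowest weight vectors, the operator acts on this copy by the scalar
$$c(e\lambda)-c(\nu).$$

We first check that $U'=U(\fB_{>0})$ equals $U$. The multiplication $U'\ot V^*\to U'$ is a map of $\fB$-modules induced from $\fB_{\le0}$, and the Casimir operator vanishes on its source. If $M$ is its kernel, the minimal relations of $U'$ are $M/\fB_1M$. So a minimal relation $V_\nu^*\subset (V^*)^{\ot e}$ has $c(\nu)=c(e\lambda)$, which forces $\nu=e\lambda$. Now $V_{2\lambda}^*$ is a relation because $\alpha_0$ is isotropic, and the ideal it generates contains every $V_{e\lambda}^*$ with $e\ge2$. Hence $U'=U$.

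We may assume $W=V_\mu$. Then $(\lambda,d\lambda-\mu)>0$. Otherwise $\beta=d\lambda-\mu$ would satisfy $(\mu,\beta)=-(\beta,\beta)<0$, although $\mu$ is dominant.

Up to sign, the transpose of $\varepsilon_u$ is the action of $u\in\fB_{-1}$ on the induced module $U\ot W^*$. If the lemma fails, some $V_\nu^*\subset U_n\ot W^*$ with $n=m+1$ is killed by $\fB_{-1}$. Since $\nu\le\mu+n\lambda$, its Casimir eigenvalue is at least
$$c((d+n)\lambda)-c(\mu+n\lambda)=c(d\lambda)-c(\mu)+2n(\lambda,d\lambda-\mu).$$
But the operator acts on all of $U\ot W^*$ by $c(d\lambda)-c(\mu)$, a contradiction.
\end{proof}

Let $F$ be a homogeneous bundle whose weights are weights of $V^{\ot d}$, and let $D$ act on its local sections by $d$. For example, we take $d=i+k$ for $\La i\cN(k)$. By \eqref{kostant}, the operator
$$Q_u=\textstyle\sum_a(z_au)\,z^a:F\to F(1)$$
is $\cO_X$-linear. It vanishes on $L$ and acts on tensor products as a derivation.

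\begin{lemma}\label{shift}
Let $j\ge1$ and $m\ge0$. Suppose $Q_u\ot1$ induces zero on $H^j(F\ot\Psi_r)$ for all $u\in V$ and all $r\le m$. Then $H^j(F\ot\Psi_m(1))$ injects into $H^{j+1}(F\ot\Psi_{m+1})$.
\end{lemma}

\begin{proof}
Put $W=H^j(F)$. By Bott's theorem its highest weights have the form $w\kappa+w\rho-\rho$, with $w\ne1$ and $\kappa$ a weight of $V^{\ot d}$. So Lemma \ref{verma} applies to $W$.

We show by induction on $r\le m+1$ that $H^j(F\ot\Psi_r)\to U_r^*\ot W$ is surjective. The case $r=0$ is trivial, and by \eqref{psi} the case $r=m+1$ is the lemma.

The formula for $\varepsilon_u$ defines a $K$-linear map of sheaves $U_r^*\ot F\to U_{r+1}^*\ot F$. Separating its last term gives
$$\partial\varepsilon_u=\varepsilon_u\partial+(-1)^r(1\ot Q_u).$$
Let $t\in U_r^*\ot W$ with $r\le m$. By induction $t$ comes from $H^j(F\ot\Psi_r)$. The displayed identity and the hypothesis show that $\varepsilon_ut$ maps to zero in $H^j(F\ot\Psi_r(1))$. Thus $\varepsilon_ut$ comes from $H^j(F\ot\Psi_{r+1})$. These elements span $U_{r+1}^*\ot W$ by Lemma \ref{verma}.
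\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Let $f\in\cN_x\subset V$. Each $z^af$ vanishes at $x$, so $Q_uf$ is the differential at $x$ of the quadric $\sum_a(z_au)(z^af)\in I_2$. Thus $Q_u$ on $\cN$ factors through $I_2\ot\cO$, and $Q_u$ on $\La i\cN(k)$ factors through $I_2\ot\La{i-1}\cN(k)$.

We prove by induction on $k$ that $H^j(\La i\cN(k)\ot\Psi_m)=0$ whenever $j\geq1$ and
$$j+k>i,\qquad\text{or}\qquad j+k=i\ \text{ and }\ m\le j-2 .$$
For $k=0$ this follows from Proposition \ref{jets} and the resolution
$$0\to\La i\cN\to\La iV\ot\cO\to\La{i-1}V\ot\cJ\to\cdots\to S^i\cJ\to0 .$$
If $(i,j,k+1,m)$ lies in the stated range, then so do $(i,j+1,k,m+1)$ and all $(i-1,j,k,r)$ with $r\le m$. Lemma \ref{shift} therefore gives the inductive step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cotangent}]
The cone over $X$ is smooth away from its vertex. So the sheafification of $\BL$ breaks into exact sequences of bundles
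$$0\to\cZ_p\to Y_p\ot\cO\to\cZ_{p-1}(1)\to0\quad(p\ge0),$$
where $\cZ_0=\cN$ and $\cZ_{-1}(1)=\cJ$.

We claim that $Q_u$ on $\cZ_p$ factors through $Y_{p+1}\ot\cO$. We have just seen this for $p=0$. The derivation $\theta=\sum_a(z_au)z^a$ of $\cA$ commutes with the differential $\delta$. By \eqref{kostant} it takes values in the kernel of $\cA\to R$, which has no homology. Defining $h$ successively on the variables, we can write $\theta=\delta h+h\delta$ for a derivation $h$ of homological degree one. The Lie derivatives along $\theta$ and $h$ induce $R$-linear maps of $\BL$, and the first equals $Q_u$ on $\BL_p$ for $p\ge1$. So on cycles $Q_u$ factors through the next term of $\BL$, as claimed.

Suppose $\cZ_{p-1}(1)$ is linear. Then $H^j(\cZ_p\ot\Psi_m)=0$ for all $j\ge2$ and all $m$, and Lemma \ref{shift} shows that $\cZ_p(1)$ is linear. Since $\cJ$ is linear, all $\cZ_p(1)$ are linear. Hence $Y_{p+1}\ot R_k\to H^0(\cZ_p(k+1))$ is surjective for $k\ge1$. This proves (1) and (2).

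For (3) we use the exact sequence
$$0\to S^2\cZ_1\to I_2\ot\cZ_1\to\La2I_2\ot\cO\to\La2\cN(2)\to0 .$$
The last term is linear by the preceding proof, so $H^j(S^2\cZ_1\ot\Psi_m)=0$ for $j\ge3$. On $S^2\cZ_1$ the map $Q_u$ factors through $Y_2\ot\cZ_1$. By Lemma \ref{shift} and induction on $k$, we get $H^j(S^2\cZ_1\ot\Psi_m(k))=0$ for $j\ge2$ and $k\ge1$. Since also $H^1(\cZ_1(k))=0$ for $k\ge1$, statement (3) follows.
\end{proof}

\section{Schubert modules}\label{schubert}

A $B$-module is \emph{excellent} if it has a filtration with quotients $H^0(Z,L_\mu)$, where $Z\subset G/B$ is a Schubert variety and $\mu$ is dominant. Examples are $K_\mu$ and $E_\mu$ for dominant $\mu$.

Let $\cQ$ be the class of $B$-modules filtered by kernels of restriction maps $H^0(Z,L_\mu)\to H^0(Z',L_\mu)$. Here $\mu$ is dominant and $Z'\subset Z$ are unions of Schubert varieties, with $Z'$ possibly empty. These restriction maps are surjective.

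We use the following theorems of Polo, Mathieu and van der Kallen \cite{Po,Mat,vdK}.
\begin{enumerate}
\item[(F1)] Let $P'\supset B$ be parabolic, $Z$ a union of Schubert varieties and $\mu$ dominant. Then $\ind_B^{P'}H^0(Z,L_\mu)=H^0(P'Z,L_\mu)$, and the higher derived functors vanish.
\item[(F2)] $N$ is excellent if and only if $N\ot Q$ is acyclic on $G/B$ for all $Q\in\cQ$.
\item[(F3)] If $N$ is excellent and $\mu$ is dominant, then $N\ot K_\mu$ is excellent.
\end{enumerate}

The next proof uses Frobenius splitting in the manner of \cite{IM,Be}.

\begin{lemma}\label{twist}
If $Q\in\cQ$ is a $P$-module, then $Q(1)$ is excellent.
\end{lemma}

\begin{proof}
By (F1) and (F2) we must show that $Q\ot L\ot\ind_B^PQ_1$ is acyclic on $X$ for all $Q_1\in\cQ$. Since $Q=\ind_B^PQ$, (F1) lets us replace the two outer factors by $H^0(Z,\cI_{Z'}\ot L_\mu)$ and $H^0(Z_1,\cI_{Z_1'}\ot L_{\mu_1})$, where all four unions are $P$-stable.

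Regard $Z$ and $Z_1$ as lying in the flag varieties $X_\mu$ and $X_{\mu_1}$ on which $L_\mu$ and $L_{\mu_1}$ are ample. The cohomology in question is then that of an ample line bundle on
$$G\times^P(Z\times Z_1)\subset X_\mu\times X\times X_{\mu_1},$$
twisted by the ideal of $G\times^P(Z'\times Z_1\cup Z\times Z_1')$. In positive characteristic these two subvarieties are compatibly Frobenius split \cite[2.3.10, 1.1.8]{BK}. The higher cohomology therefore vanishes, also in characteristic zero \cite[1.2.8, \S1.6]{BK}.
\end{proof}

Call a $B$-module \emph{tame} if it has the form $W/Q$, with $W$ a $G$-module and $Q\in\cQ$. For a tame $P$-module $N$, put $N_0=N$ and define $N_{r+1}$ by
\begin{equation}\label{syz}
0\to N_{r+1}(-1)\to H^0(N_r)\ot\cO\to N_r\to0 .
\end{equation}

\begin{lemma}\label{tame}
\begin{enumerate}
\item If $N$ is tame and $N'$ is excellent, then $N\ot N'$ is acyclic and $H^0(N)\ot H^0(N')\to H^0(N\ot N')$ is surjective.
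\item Extensions of tame modules are tame. In particular, excellent modules are tame.
\item If $N$ is a tame $P$-module, then $N(1)$ and all $N_r$ with $r\ge1$ are excellent.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from (F2). In particular tame modules are acyclic. So in an extension $0\to W'/Q'\to N\to W''/Q''\to0$, the map from $W''$ lifts to $N$. The kernel of $W'\oplus W''\to N$ is an extension of $Q''$ by $Q'$, which proves (2).

For (3), write $N=W/Q$. Then $N(1)=W(1)/Q(1)$, and $N_1$ is a direct summand of $Q(1)$ because $W\to H^0(N)$ is split surjective. Both are excellent by Lemma \ref{twist}, (F2) and (F3). Now iterate.
\end{proof}

\begin{lemma}\label{linear}
Let $F_0,F_1,\dots$ be acyclic bundles on $X$. Suppose there are exact sequences $0\to F_{r+1}(-1)\to F_r'\to F_r\to0$ with each $F'_r$ linear. Then every $F_r$ is linear. In particular, tame $P$-modules are linear.
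\end{lemma}

\begin{proof}
For $j\ge1$ we have $H^j(F_r\ot\Psi_m)=H^{j+1}(F_{r+1}\ot\Psi_m(-1))$. This group vanishes for $m=0$. By \eqref{psi} it is therefore, for $m>0$, a quotient of $H^j(F_{r+1}\ot\Psi_{m-1})$. Conclude by induction on $m$.
\end{proof}

\begin{lemma}\label{tor}
Let $N$ be a tame $P$-module and $\BF$ the minimal resolution of $\Gamma N$, so that $\BF_r=H^0(N_r)\ot R(-r)$. Let $F$ be a coherent sheaf such that
$$H^0(N_r)\ot H^0(F(k))\to H^0(N_r\ot F(k))$$
is surjective for all $r\ge1$ and $k\ge0$. Let $M$ be the image of $\Gamma N\ot\Gamma F$ in $\Gamma(N\ot F)$. If $\Gamma F$ is a module over a Koszul quotient $\bar R$ of $R$, then
$$\Tor^{\bar R}_m(\BF\ot_R\Gamma F,K)_m\to\Tor^{\bar R}_m(M,K)_m$$
is surjective for all $m$.
\end{lemma}

\begin{proof}
Let $\mathbb K$ be the kernel of the map of complexes $\BF\ot_R\Gamma F\to M$. By \eqref{syz}, its cycles of homological degree $r$ and internal degree $r+1+k$ are $H^0(N_{r+1}\ot F(k))$. For $k\ge0$ these are boundaries by hypothesis. So $H_r(\mathbb K)$ is a sum of copies of $K(-r)$. As $\bar R$ is Koszul, $\Tor^{\bar R}_{m-1}(\mathbb K,K)$ is concentrated in degree $m-1$, and the lemma follows.
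\end{proof}

\section{Case of long roots}\label{long}

In this section we prove Proposition \ref{jets} under the assumption
\begin{equation}\tag{$*$}
\text{each marked short root $\alpha_j$ has $\lambda_j\ge2$, and $\lambda_j\ge3$ in type $G_2$.}
\end{equation}

Let $J=\{j:\lambda_j=1\}$. The $P$-module $\cJ$ has a basis consisting of $\ell$, of weight $\lambda$, and vectors $x_\beta$ of weight $\lambda-\beta$. Here $\beta$ runs over the positive roots that involve a marked node. Put $x_j=x_{\alpha_j}$. By $(*)$, all marked coordinates of these weights are nonnegative, except that for $j\in J$ the vector $x_j$ has $j$-th coordinate $-1$.

Let $\Phi_0$ be the set of roots congruent to some $\alpha_j$, $j\in J$, modulo the unmarked simple roots. The $x_\beta$ with $\beta\notin\Phi_0$ span a submodule of $\cJ$. Its semisimplification $E$ is a sum of modules $E_\mu$ with $\mu$ dominant. Let $\cJ_0$ be the quotient, and put $\cJ'=\cJ_0\oplus E$, an associated graded module of $\cJ$. On $\cJ'$ a root vector $f_\beta$ in the nilradical of $P$ acts as $x_\beta\,\partial/\partial\ell$ if $\beta\in\Phi_0$, and as zero otherwise.

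For $\Theta\subset J$ let $C_\Theta\subset G/B$ be the union of the curves $C_j=B_j/B$, $j\in\Theta$. Let $C_\emptyset$ be the base point.

\begin{lemma}\label{strings}
Each of $S^i\cJ'$ and $S^i\cJ_0$ has a filtration with quotients $H^0(PC_\Theta,L_{\mu+e\lambda})$. Here $\mu$ is dominant, it is the weight of a form $t$ of degree $i-e$ in the variables $x_\beta$ of that module, and $\Theta=\{j\in J:\mu_j=0\}$.
\end{lemma}

\begin{proof}
Let $F$ be either module. Define the height of a weight $i\lambda-\sum c_k\alpha_k$ to be the sum of the $c_k$ over unmarked $k$. The irreducible Levi components of $F$ whose highest weight has height at least $h$ span a $P$-submodule. Let $F^h$ be the successive quotients of this filtration.

Dividing $F^h$ by its weight spaces of height greater than $h$ gives a $B$-module $\bar F^h$. We identify it with the space of Levi highest weight vectors of height $h$. The only root vectors of $B$ acting nontrivially on it are the $f_{\alpha_j}=x_j\,\partial/\partial\ell$, $j\in J$. By the Borel--Weil theorem for the Levi factor, the natural map $F^h\to\ind_B^P\bar F^h$ is an isomorphism. By (F1) it suffices to filter $\bar F^h$ by modules $H^0(C_\Theta,L_{\mu+e\lambda})$.

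Consider a Levi highest weight form in the $x_\beta$, of weight $\kappa$. We have $\kappa_k\ge0$ for $k\notin J$. We also have $\kappa_j+\kappa_k\ge0$ for distinct $j,k\in J$, since this holds for each variable. If $\kappa_j=-s<0$, then every monomial of the form is divisible by $x_j^s$. The quotient is a highest weight form with $j$-th coordinate zero, so its weight is dominant.

Choose a homogeneous weight basis $\{t\}$ for the highest weight forms of dominant weight. By the preceding paragraph, $\bigoplus_h\bar F^h$ has the basis
$$\ell^et,\qquad \ell^{e-s}x_j^st\quad(j\in\Theta,\ 1\le s\le e),$$
where $e=i-\deg t\geq 0$ and $\Theta$ is determined by the weight $\mu$ of $t$. Filter by the degree of $t$. Suppose $k\in J$, and either $s>0$ and $k\ne j$, or $s=0$ and $k\notin\Theta$. Then all coordinates of the weight of $x_kx_j^st$ are at least $-s$, so its expansion involves only forms $t'$ with $\deg t'>\deg t$. Thus the filtration is $B$-stable. In the associated graded module, the vectors displayed above for a given $t$ span a copy of $H^0(C_\Theta,L_{\mu+e\lambda})$.
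\end{proof}

It follows that $S^i\cJ$ is tame, hence linear. This proves Proposition \ref{jets}(1) under $(*)$.

For nonempty $\Theta$ and dominant $\kappa$ there is an exact sequence
\begin{equation}\label{mv}
0\to H^0(C_\Theta,L_\kappa)\to\bigoplus_{j\in\Theta}H^0(C_j,L_\kappa)\to K_\kappa^{\,\Theta}/K_\kappa\to0 .
\end{equation}
Let $F$ be a coherent sheaf on $G/B$. Suppose that for each $j\in\Theta$ we have $R^1\pi_{j*}F=0$, that $F_j=\pi_j^*\pi_{j*}F$ is a subsheaf of $F$, and that $F_j\ot L_\kappa$ is acyclic. The projection formula gives $H^*(F\ot H^0(C_j,L_\kappa))=H^*(F_j\ot L_\kappa)$. So \eqref{mv} yields
\begin{equation}\label{h1}
H^1\big(F\ot H^0(C_\Theta,L_\kappa)\big)=\coker\Big(H^0(F\ot L_\kappa)\to\bigoplus_{j\in\Theta}H^0(F/F_j\ot L_\kappa)\Big).
\end{equation}

\begin{lemma}\label{gen}
The algebra $\bigoplus_iH^0(S^i\cJ)$ is generated by $H^0(\cJ)$.
\end{lemma}

\begin{proof}
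Since all $S^i\cJ'$ are acyclic, we may replace $\cJ$ by $\cJ'$. The symmetric powers of $E$ are excellent, so by Lemma \ref{tame}(1) we may further replace it by $\cJ_0$. We have $\cJ_0=H^0(Z,L)$ with $Z=PC_J$. Let $M=\ker(V\to\cJ_0)\in\cQ$. By induction on $i$, the cokernel of $S^iV\to H^0(S^i\cJ_0)$ is a quotient of $H^1(M\ot S^{i-1}\cJ_0)$.

Suppose $V_\nu$ occurs in this cokernel. Then it occurs in $H^1(M\ot H^0(C_\Theta,L_\kappa))$ for one of the pieces of $S^{i-1}\cJ_0$ in Lemma \ref{strings}, with $\kappa=\mu+e\lambda$. By (F2) we must have $e\ge1$ and $|\Theta|\ge2$. Apply \eqref{h1} to $M$, for which $M_j=\ker(V\to H^0(B_jZ,L))$. Since $\bigcap_j M_j\in\cQ$, the module $V_\nu$ occurs in $H^0(M'\ot L_\kappa)$, where
$$M'=\coker\Big(M\to\bigoplus_{j\in\Theta}M/M_j\Big).$$

Regard $Z$ as a subvariety of $X$. The character of the sections of $L$ on a union of Schubert varieties is a sum over its cells. Each cell contributes the sections on its closure that vanish on its boundary. So the only cells contributing to $M'$ are those in $(B_jZ\cap B_kZ)\setminus Z$ with $j\ne k$.

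The extremal weight of such a cell is
$$\lambda-\beta-a\alpha_j=\lambda-\beta'-b\alpha_k,$$
where $\beta,\beta'\in\Phi_0$, $a=1-\beta_j\ge1$ and $b\ge1$. Comparing coefficients of marked roots gives $a=b=1$, $\beta=\alpha_k+\gamma$ and $\beta'=\alpha_j+\gamma$, with $\gamma$ a sum of unmarked simple roots. As $\beta_j=0$, the node $j$ is adjacent neither to $k$ nor to the support of $\gamma$. The support of the root $\beta'$ is connected, so $\gamma=0$. The closure of the cell is therefore $C_j\times C_k$, and it contributes the single weight $\lambda-\alpha_j-\alpha_k$.

Thus $\nu=\kappa+\lambda-\alpha_j-\alpha_k$ with $j,k\in\Theta$ not adjacent. For $\beta\in\Phi_0\setminus\{\alpha_j,\alpha_k\}$, the $j$-th and $k$-th coordinates of $\lambda-\beta$ have positive sum. Hence $\mu_j=\mu_k=0$ forces $t=(x_jx_k)^n$ for some $n$, up to a scalar. The $\nu$-weight space of $S^i\cJ_0$ is then spanned by $\ell^{e-1}(x_jx_k)^{n+1}$, so $V_\nu$ occurs at most once in $H^0(S^i\cJ_0)$.

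Let $v\in V$ be a highest weight vector. The monomial just found is the image of the highest weight vector
$$v^{e-1}\big((f_{\alpha_j}v)(f_{\alpha_k}v)-v\cdot f_{\alpha_j}f_{\alpha_k}v\big)^{n+1}\in S^iV.$$
So $V_\nu$ does not occur in the cokernel, a contradiction.
\end{proof}

\begin{lemma}\label{square}
In $H^0(S^2\cJ)$ we have $H^0(\cJ)\cdot H^0(\cJ)=V\cdot H^0(\cJ)$.
\end{lemma}

\begin{proof}
Sections of $\cJ$ are $1$-forms of degree one on the punctured cone over $X$, and $V$ consists of the exact ones. Let $W$ be a $G$-stable complement of $V$. Let $\iota_a,\iota^a$ denote contraction with the vector fields $z_a,z^a$. By \eqref{kostant} the tensor field $\sum z_a\ot z^a$ vanishes on the cone. For $\omega,\omega'\in W$, Cartan's formula therefore gives
$$0=\sum_a(\iota_ad\omega)(\iota^ad\omega')=\sum_a(z_a\omega-d\iota_a\omega)(z^a\omega'-d\iota^a\omega').$$
Hence $\sum_a(z_a\omega)(z^a\omega')\in V\cdot H^0(\cJ)$.

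It remains to see that $\sum z_a\ot z^a$ is invertible on $W\ot W$. If $V_\mu,V_{\mu'}\subset W$, then $\mu,\mu'<\lambda$, and the eigenvalues on $V_\mu\ot V_{\mu'}$ are at least $(\lambda,\lambda)-(\mu,\mu')>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}(2) under $(*)$]
Put $\Gamma^i=\Gamma(S^i\cJ)$, and apply Lemma \ref{tor} with $N=\cJ$, $F=S^{i-1}\cJ$ and $\bar R=R$. Its hypothesis holds by Lemma \ref{tame}. The module $\Gamma^i$ is generated in degree zero. So by Lemma \ref{gen}, the natural splitting $S^i\cJ\to\cJ\ot S^{i-1}\cJ$ makes $\Gamma^i$ a direct summand of the module $M$ of Lemma \ref{tor}. Hence the product
$$\Tor^R(\Gamma^1,K)\ot\Tor^R(\Gamma^{i-1},K)\to\Tor^R(\Gamma^i,K)$$
is surjective.

The algebra $\bigoplus_i\Tor^R(\Gamma^i,K)$ is graded commutative, and we have shown that $\Tor^R_m(\Gamma^i,K)$ is spanned by products of $i$ homogeneous elements of $\Tor^R(\Gamma^1,K)$. If $i\ge m+2$, at least two of the factors lie in $\Tor^R_0(\Gamma^1,K)=H^0(\cJ)$. By Lemma \ref{square} one of them can be taken in $V$.
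\end{proof}

\section{Case of short roots}\label{short}

We now remove the assumption $(*)$. Embed $G$ in the group $\tilde G$ obtained by enlarging its factors as follows:
$$\begin{array}{c|c|c}
\text{factor of }G&\text{factor of }\tilde G&\text{chosen lifts of the nodes}\\ \hline
\mathsf B_n&\mathsf D_{n+1}&1,\dots,n\\
\mathsf C_n&\mathsf A_{2n-1}&1,\dots,n\\
\mathsf F_4&\mathsf E_6&2,4,3,1\\
\mathsf G_2&\mathsf B_3&1,2
\end{array}$$
Restriction sends positive roots, simple roots and fundamental weights of $\tilde G$ onto those of $G$. A long root has one preimage and a short root has two.

Use the chosen nodes to lift $\lambda$, and let a tilde indicate the corresponding objects for $\tilde G$. Then $\tilde X$ satisfies $(*)$, $X\subset\tilde X$, and $\tilde L$ restricts to $L$.

For $Z\subset\tilde G/\tilde B$ put $Z^j=\pi_j^{-1}\pi_j(Z)$. Let $\mathcal Y$ be the family of varieties obtained from $G/B\subset\tilde G/\tilde B$ by repeating these operations. The weight $2\rho-\tilde\rho$ of $G$ is dominant. So by He and Thomsen \cite[Theorem 1.1(1)]{HT}, in large characteristic $\tilde G/\tilde B$ has a Frobenius splitting along an ample divisor that is compatible with all members of $\mathcal Y$. By \cite[1.2.1, 1.4.8, \S1.6]{BK} this has two consequences in characteristic zero. Unions of members of $\mathcal Y$ have reduced intersections, and for any such union $Z$,
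\begin{equation}\label{ht}
\cI_Z\ot L_\mu\ \text{ is acyclic for all dominant }\mu .
\end{equation}

Let $Z\in\mathcal Y$. Applying \eqref{ht} to large ample bundles from $\tilde G/\tilde B_j$ gives $R\pi_{j*}\cI_Z=\cI_{\pi_j(Z)}$. So for an excellent $\tilde B$-module $N$,
$$H^*(\cI_Z\ot\ind_{\tilde B}^{\tilde B_j}N)=H^*(\cI_{Z^j}\ot N).$$
By (F1), the sections of $L_\mu$ on a Schubert variety are obtained from $K_\mu$ by iterating such inductions. Therefore
\begin{equation}\label{res}
\cI_Z\ot N\ \text{ is acyclic for $Z\in\mathcal Y$ and $N$ excellent.}
\end{equation}

\begin{lemma}\label{restrict}
Let $N=S^i\tilde\cJ$, with $N_r$ defined on $\tilde X$ by \eqref{syz}. For all $r,k\ge0$ and all dominant weights $\mu$ of $G$:
\begin{enumerate}
\item $N_r|_X\ot E_\mu$ is acyclic on $X$;
\item $H^0(\tilde X,N_r(k))\to H^0(X,N_r(k))$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
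Lift $\mu$ to a dominant weight of $\tilde G$. The cohomology in (1) is that of $N_r\ot L_\mu$ on $G/B$. By Lemma \ref{tame}(3), (F3) and \eqref{res}, only the case $r=k=0$ needs proof. By Lemma \ref{strings} we may replace $N$ by $H^0(\tilde PC_\Theta,L_\kappa)$ with $|\Theta|\ge2$.

Inducing \eqref{mv} to $\tilde P$ gives an exact sequence $0\to N\to N'\to N''\to0$ with $N',N''$ excellent. The map $H^0(N'\ot L_\mu)\to H^0(N''\ot L_\mu)$ is surjective on $\tilde G/\tilde B$, because $N\in\cQ$. By \eqref{res} it is then surjective on $G/B$, where both bundles are acyclic. This proves (1).

For (2), let $Z\in\mathcal Y$ be the preimage of $X$. We must show that $H^1(\cI_Z\ot H^0(C_\Theta,L_\kappa))=0$. It is enough to prove that $Z^j\cap Z^k=Z$ for distinct marked nodes $j,k$. Indeed, reducedness of intersections then makes $\cI_Z\to\bigoplus_{j\in\Theta}\cI_Z/\cI_{Z^j}$ surjective. Its kernel is the ideal of $\bigcup_jZ^j$, so \eqref{h1} and \eqref{ht} give the vanishing.

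A point of $\tilde G/\tilde B$ has images $y_s\in\tilde G/\tilde P_s$ for the marked nodes $s$. It lies in $Z$ if and only if each $y_s$ belongs to $G/P_s$ and these points are pairwise incident for $G$. For a point of $Z^j\cap Z^k$, only the incidence of $y_j$ with $y_k$ needs checking.

We may assume $j,k$ lie in the same simple factor. Order them so that either $\alpha_k$ is long, or both are short and $k$ is nearer to the long nodes. Acting by $G$, we may assume that $y_k$ is the base point and $y_j$ is the translate of the base point by an element $w$ of the Weyl group of $G$. Incidence for $\tilde G$ says that $\tilde\omega_j-w\tilde\omega_j$ does not involve $\tilde\alpha_k$. The support of this difference is either empty, or connected and containing $j$. So it also avoids the second lift of $k$, if there is one. Thus $\omega_j-w\omega_j$ does not involve $\alpha_k$, which is incidence for $G$.
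\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}]
For dominant $\mu$ the bundle $E_\mu$ is excellent, hence linear on $X$. Restrict \eqref{syz} to $X$ and tensor with $E_\mu$. Lemmas \ref{linear} and \ref{restrict}(1) show that $S^i\tilde\cJ|_X\ot E_\mu$ is linear.

Let $\mathcal C=\ker(\tilde\cJ|_X\to\cJ)=N^*_{X/\tilde X}(1)$. Its weights are $\lambda-\beta$, where $\beta$ is a positive root with two lifts that both involve marked nodes. Such a $\beta$ is short and not simple, so $\beta_j\le1$ for all $j$. Hence each $\La a\mathcal C$ is filtered by modules $E_\mu$ with $\mu$ dominant. In the finite resolution
$$\cdots\to\La2\mathcal C\ot S^{i-2}\tilde\cJ|_X\to\mathcal C\ot S^{i-1}\tilde\cJ|_X\to S^i\tilde\cJ|_X\to S^i\cJ\to0,$$
all terms to the left of $S^i\cJ$ are therefore linear. It follows that $S^i\cJ$ and the kernel of $S^i\tilde\cJ|_X\to S^i\cJ$ are linear. This proves (1).

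For (2), consider the maps
$$\Tor_m^{\tilde R}(\Gamma(S^i\tilde\cJ),K)\to\Tor_m^R(\Gamma(S^i\tilde\cJ|_X),K)\to\Tor_m^R(\Gamma(S^i\cJ),K).$$
The first is surjective by Lemma \ref{restrict}(2) and Lemma \ref{tor}, applied on $\tilde X$ to $F=\cO_X$ and the quotient $R$ of $\tilde R$. The second is surjective because the kernel above is linear. Both commute with multiplication by linear forms, so (2) for $X$ follows from (2) for $\tilde X$.
\end{proof}

This completes the proofs of Theorems \ref{singthm} and \ref{genthm}.

\section{Cases of a CHSS and of $X=E_8/P_1$}\label{examples}

\subsection{Proof of Corollary \ref{chss}}
Each simple factor has one marked root $\alpha_j$. It is long, and $\lambda$ has value $1$ on the coroot of the highest root of that factor. So every weight $\mu$ of $V$ has $\mu_j\ge-1$. The marked coordinates of the weights of $\La3\cN(2)$ are therefore at least $-1$. By Bott's theorem all its composition factors are acyclic, and Theorem \ref{genthm} applies. \qed

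\begin{example}
For the spinor variety $D_7/P_7$, the composition factors of $\cN(1)$ are $E_{\omega_3}$ and $E_{\omega_1}$. Their tensor product contributes $V_{\omega_4}$ to $H^0(\La2\cN(2))$. This module does not occur in $\La2I_2=\La2(\La3K^{14})$, so Theorem \ref{genthm} recovers the quartics found in \cite{LW}.
\end{example}

\subsection{Proof of Theorem \ref{e8thm}}
We must show that $V_{2\omega_3}$ occurs in $H^1(\La3\cN(2))$. The Levi factor has type $D_7$. Write weights in orthonormal coordinates $(a_0;a_1,\dots,a_7)$ adapted to $D_7\subset D_8\subset E_8$, with
$$\lambda=\omega_1=(2;0^7),\qquad\alpha_1=(\tfrac12;(-\tfrac12)^7),\qquad\alpha_3=(0;0^5,1,1).$$
Exponents indicate repeated entries. Put $\nu=2\omega_3=(7;1^7)$.

Under $D_8$ we have $V=\mathbf{135}\oplus\mathbf{1820}\oplus\mathbf{1920}$. These are the traceless symmetric square of $K^{16}$, its fourth exterior power, and a vector-spinor module. Let $W=K^{14}$, and let $\Sigma$ be the half-spin module of highest weight $((\frac12)^7)$. Restricting to $D_7$, the components with $a_0>0$ are:
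$$\begin{array}{c|c|c|c|c}
a_0&2&3/2&1&1/2\\ \hline
V&K&\Sigma&W\oplus\La3W&W\ot\Sigma\\
\cJ&K&\Sigma&W&0\\
\cN&0&0&\La3W&W\ot\Sigma
\end{array}$$

By Bott's theorem, a composition factor $E_\kappa$ of $\La3\cN(2)$ has $H^0$, $H^1$ or $H^2$ equal to $V_\nu$ exactly when $\kappa$ is, respectively,
$$\nu=(7;1^7),\qquad \nu-\alpha_1=(\tfrac{13}2;(\tfrac32)^7),\qquad \nu-3\alpha_3-4\alpha_1=(5;3^5,0,0).$$
We show that the middle weight occurs and the other two do not. The resulting copy of $V_\nu$ then survives in the spectral sequence of a composition series.

\emph{The first weight does not occur.} The part of $\La3\cN(2)$ with $a_0=7$ is $\La3(\La3W)$. The $D_7$-module of highest weight $(1^7)$ is a summand of $\La7W$. Since $\La7W\cong\La7W\ot\det$ as $O(W)$-modules, it is enough to exclude nonzero $O(W)$-maps $\La3(\La3W)\to\La7W$.

By the first fundamental theorem of invariant theory, the $O(W)$-maps $(\La3W)^{\ot3}\to\La7W$ are spanned by
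$$a\ot b\ot c\mapsto\textstyle\sum_s\iota_sa\wedge\iota_sb\wedge c$$
and the maps obtained by permuting $a,b,c$. Here the $\iota_s$ are the contractions with an orthonormal basis. This expression is symmetric in $a$ and $b$, so it vanishes on $\La3(\La3W)$.

\emph{The second weight occurs.} The part with $a_0=13/2$ is $\La2(\La3W)\ot W\ot\Sigma$. The wedge product maps $\La2(\La3W)\ot W$ onto $\La7W$. The Cartan product of the summand of highest weight $(1^7)$ with $\Sigma$ has highest weight $((\frac32)^7)$.

\emph{The third weight does not occur.} If it did, $(1;3^5,0,0)$ would be a sum of three weights of $V$. Each of these has length at most $2$, whereas this vector has length $\sqrt{46}>6$.

Hence $V_{2\omega_3}\subset H^1(X,\La3\cN(2))$. By Theorem \ref{genthm} it is a module of minimal generators of degree five. \qed

\begin{thebibliography}{CLPS}

\bibitem[Av]{Av} L. Avramov, \emph{Infinite free resolutions}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998.

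\bibitem[Be]{Be} R. Bezrukavnikov, \emph{Koszul property and Frobenius splitting of Schubert varieties}, arXiv:alg-geom/9502021.

\bibitem[BK]{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[CeP]{CP} M. Cederwall and J. Palmkvist, \emph{Superalgebras, constraints and partition functions}, arXiv:1503.06215.

\bibitem[CLPS]{CLPS} D. Choi, J. Lacini, J. Park and J. Sheridan, \emph{Singularities and syzygies of secant varieties of smooth projective varieties}, arXiv:2502.19703.

\bibitem[ChP]{ChP} D. Choi and J. Park, \emph{Effective results on projective normality of the first and second secant varieties}, arXiv:2606.30002.

\bibitem[CS]{CS} C.-C. Chou and L. Song, \emph{Singularities of secant varieties}, Int. Math. Res. Not. (2018).

\bibitem[CI]{CI} J. A. Christophersen and N. Ilten, \emph{Vanishing cotangent cohomology for Pl\"ucker algebras}, arXiv:1409.3432.

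\bibitem[Ga]{Ga} V. Galgano, \emph{Secant varieties of lines of cominuscule varieties}, arXiv:2410.08158.

\bibitem[HT]{HT} X. He and J. F. Thomsen, \emph{On Frobenius splitting of orbit closures of spherical subgroups in flag varieties}, Transform. Groups 17 (2012); arXiv:1006.5175.

\bibitem[IM]{IM} S. P. Inamdar and V. B. Mehta, \emph{Frobenius splitting of Schubert varieties and linear syzygies}, Amer. J. Math. 116 (1994).

\bibitem[K1]{Kac78} V. G. Kac, \emph{Infinite-dimensional algebras, Dedekind's $\eta$-function, classical M\"obius function and the very strange formula}, Adv. Math. 30 (1978).

\bibitem[K2]{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem[vdK]{vdK} W. van der Kallen, \emph{Lectures on Frobenius splittings and $B$-modules}, Tata Institute of Fundamental Research, 1993.

\bibitem[Ko]{Ko} S. Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. 102 (2000).

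\bibitem[LM]{LM} J. M. Landsberg and L. Manivel, \emph{On the ideals of secant varieties of Segre varieties}, Found. Comput. Math. 4 (2004).

\bibitem[LW1]{LW} J. M. Landsberg and J. Weyman, \emph{On secant varieties of compact Hermitian symmetric spaces}, J. Pure Appl. Algebra 213 (2009), 2075--2086.

\bibitem[LW2]{LWtan} J. M. Landsberg and J. Weyman, \emph{On tangential varieties of rational homogeneous varieties}, J. London Math. Soc. 76 (2007), 513--530.

\bibitem[Man]{Ma} L. Manivel, \emph{On spinor varieties and their secants}, SIGMA 5 (2009), 078.

\bibitem[MM]{MM} L. Manivel and M. Micha\l ek, \emph{Secants of minuscule and cominuscule minimal orbits}, arXiv:1401.1956.

\bibitem[Mat]{Mat} O. Mathieu, \emph{Filtrations of $B$-modules}, Duke Math. J. 59 (1989).

\bibitem[MOZ]{MOZ} M. Micha\l ek, L. Oeding and P. Zwiernik, \emph{Secant cumulants and toric geometry}, Int. Math. Res. Not. (2015).

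\bibitem[Po]{Po} P. Polo, \emph{Vari\'et\'es de Schubert et excellentes filtrations}, Ast\'erisque 173--174 (1989).

\bibitem[Ra]{Ra} C. Raicu, \emph{Secant varieties of Segre--Veronese varieties}, Algebra Number Theory 6 (2012).

\bibitem[Ul]{Ul} B. Ullery, \emph{On the normality of secant varieties}, Adv. Math. 288 (2016), 631--647.

\bibitem[Wa]{Wa} J. Wahl, \emph{On cohomology of the square of an ideal sheaf}, J. Algebraic Geom. 6 (1997).

\bibitem[We]{We} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Math. 149, 2003.

\end{thebibliography}

\end{document}
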